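\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\C}{{\mathbb C}}\newcommand{\F}{{\mathbb F}}
\newcommand{\K}{{\mathbb K}}\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sA}{{\mathcal A}}\newcommand{\sB}{{\mathcal B}}
\newcommand{\sC}{{\mathcal C}}\newcommand{\sE}{{\mathcal E}}
\newcommand{\sG}{{\mathcal G}}\newcommand{\sM}{{\mathcal M}}
\newcommand{\sP}{{\mathcal P}}\newcommand{\sS}{{\mathcal S}}
\newcommand{\sU}{{\mathcal U}}\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
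\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\begin{document}

\title[Characteristic equivalent Fuchsian lattices]
{On the commensurability of characteristic\\ equivalent Fuchsian lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_1$ and $X_2$ be closed hyperbolic surfaces, and assume that the
trace field of $X_1$ is not a number field. This excludes only countably
many surfaces. We prove that if $X_1$ and $X_2$ have the same set of
lengths of closed geodesics, multiplicities being ignored, then they are
commensurable, and the pair comes from elementwise conjugate subgroups of
a finite group. Commensurability already follows if the two sets of
lengths agree up to bounded denominators.
\end{abstract}

\maketitle

\section{Introduction}
A basic problem of spectral geometry is to decide how much of a locally
symmetric space can be read from the lengths of its closed geodesics. The
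examples of Vign\'eras \cite{V} and Sunada \cite{S} show that the isometry
class cannot. In these examples the two spaces have a common finite cover,
so one asks whether the lengths determine the commensurability class.

Reid \cite{R1} proved that they do for arithmetic hyperbolic surfaces.
Prasad and Rapinchuk \cite{PR1} treated arithmetic lattices in absolutely
almost simple groups by means of weak commensurability, and studied the
fields generated by the lengths in \cite{PR2}. Bhagwat, Pisolkar and Rajan
\cite{BPR} introduced \emph{characteristic equivalence}, the equality of
the sets of characteristic polynomials in the adjoint representation.
Pisolkar and Rajan \cite{PiR} showed that, with a few exceptions, the
splitting fields of these polynomials determine the Killing--Cartan type
of the ambient group.

These methods recover an algebraic group. For an arithmetic lattice, the
group together with its field of definition gives the commensurability
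class. For a non-arithmetic lattice it does not, and most Fuchsian lattices
are non-arithmetic. The problem for them is raised in \cite{R2} and
\cite[Section 10]{PR3}.

The main earlier result in this direction is due to Wolpert \cite{W} (see
also \cite{BLS}): outside a proper analytic subset of Teichm\"uller space,
the lengths counted with multiplicity determine the surface. The
exceptional set has positive dimension in large genus, and it contains
every surface for which the question is of interest. Without
multiplicities there are many more examples. Leininger, McReynolds,
Neumann and Reid \cite{LMNR} used elementwise conjugate subgroups of finite
groups to construct surfaces with the same set of lengths and arbitrarily
large ratio of areas.

In this paper we show that, outside a countable set of surfaces, the set of
lengths determines the commensurability class, and that the construction of
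\cite{LMNR}, applied to orbifolds, gives every pair with the same set of
lengths (Theorem \ref{main} and Corollary \ref{converse}). We do not settle
the case of non-arithmetic surfaces with algebraic traces, nor that of
lengths which agree only up to unbounded denominators.

The two surfaces are first deformed along an algebraic curve. The main step
is to find a combination of the resulting length functions which is
minimized only on finitely many closed geodesics. This is a problem of
ergodic optimization. Minimizing sets need not be periodic \cite{BM}, and
the theorems which make them so after a perturbation \cite{Co,GSZ} use
perturbations that are not available here. We borrow sub-actions from
\cite{CLT}, extremal norms from \cite{Ba}, and the cross-ratio form of the
Aubry--Mather twist inequality from \cite{BR}. The new ingredient is a
descent on the complexity of the minimizing set, driven by reversing the
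twist at smaller and smaller scales.

\section{Characteristic equivalence}
A \emph{surface} is a closed orientable hyperbolic surface
$X=\Gamma\backslash\mathbb H$. We lift $\Gamma$ to $SL_2(\R)$, and identify
the isometry group of $\mathbb H$ with $PGL_2(\R)$. The translation length
of $\gamma\in\Gamma$ is given by $|\tr\gamma|=2\cosh(\ell(\gamma)/2)$. Put
$L(X)=\{\ell(\gamma):\gamma\neq1\}$. The eigenvalues of $Ad(\gamma)$ are
$1$ and $e^{\pm\ell(\gamma)}$, so two such lattices are characteristic
equivalent exactly when $L(X_1)=L(X_2)$. The letters $c$ and $K$ denote
small and large positive constants, which may change from line to line.

\begin{defn}
Let $N\geq1$ be an integer. Surfaces $X_1,X_2$ are \emph{$N$-equivalent} if
$N\cdot L(X_1)\subset L(X_2)$ and $N\cdot L(X_2)\subset L(X_1)$. A surface
is \emph{transcendental} if $\tr\gamma$ is transcendental for some
$\gamma\in\Gamma$.
\end{defn}

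\begin{example}
Commensurable surfaces are $N$-equivalent for some $N$. A surface of given
genus is determined by finitely many traces, so all but countably many
surfaces are transcendental.
\end{example}

\subsection{Algebraic deformations}
Let $X_i=\Gamma_i\backslash\mathbb H$, $i=1,2$, be $N$-equivalent, with
$X_1$ transcendental.

\begin{proposition}\label{deform}
There are a compact Riemann surface $B$, representations
$\rho:\Gamma_i\to SL_2(\C(B))$ and a coordinate disc
$\Delta=\{|t|<1\}\subset B$ such that:
\begin{enumerate}
\item $\rho_t$ is quasi-Fuchsian for $t\in\Delta$ and Fuchsian for real
$t$, and $\rho_0$ is the inclusion;
\item if $\ell(\gamma')=N\ell(\gamma)$ with
$\gamma,\gamma'\in\Gamma_1\cup\Gamma_2$, then
$\tr\rho(\gamma')=\pm\tr\rho(\gamma^N)$;
\item some $\tr\rho_t(\gamma)$ has non-zero derivative at $t=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $R\subset\R$ be the $\Q$-algebra generated by the matrix entries of
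both groups. The inclusion is a real point of $\operatorname{Spec}R$ lying
over the generic point. It is therefore smooth, and the differential of a
transcendental trace does not vanish there. Cutting by real hyperplanes
gives a curve, smooth at this point, along which that differential is
non-zero. Let $B$ be the smooth projective model of its component through
the point. All relations in $R$ persist, which gives (2). Since being
quasi-Fuchsian is an open condition, a rescaled real local coordinate
gives (1).
\end{proof}

Let $\ell_t(\gamma)$ be the translation length of $\rho_t(\gamma)$. For
$p\in B$ put
\[ d_p(\gamma)=2\max\{0,-\ord_p\tr\rho(\gamma)\}. \]
This is the translation length of $\rho(\gamma)$ on the Bruhat--Tits tree
of $SL_2$ over the completion of $\C(B)$ at $p$. It vanishes identically for
all but finitely many $p$, and $d_p\leq K\ell_0$.

\begin{defn}
A \emph{weight} is a finitely supported function $\eta:(-1,1)\to\R$. We
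measure weights in the $\ell^1$-norm, write $\delta_t$ for the unit mass at
$t$, and put $\ell_\eta=\sum\eta(t)\ell_t$. A \emph{defect} is a function
$D=\ell_\eta-\kappa d_p$ on $\Gamma_1\cup\Gamma_2$, with $\kappa>0$.
\end{defn}

By Proposition \ref{deform}(2),
\begin{equation}\label{partner}
\ell(\gamma')=N\ell(\gamma)\ \Longrightarrow\ D(\gamma')=ND(\gamma),\quad
d_p(\gamma')=Nd_p(\gamma).
\end{equation}

\subsection{A theorem of Laurent}
We use the Mordell--Lang theorem for tori in the following form.

\begin{theorem}[\cite{L}]\label{laurent}
The zero set of a finite linear combination of characters $\Z^m\to\C^*$ is
a finite union of cosets of subgroups of $\Z^m$.
\end{theorem}

\section{Main theorems and a reduction}

\begin{theorem}\label{main}
Let $X_i=\Gamma_i\backslash\mathbb H$, $i=1,2$, be $N$-equivalent surfaces,
with $X_1$ transcendental. Then $X_1$ and $X_2$ are commensurable.

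More precisely, after conjugating $\Gamma_2$, there is a discrete group
$\Omega\subset PGL_2(\R)$ containing both $\Gamma_i$, such that the $N$-th
power of every element of either $\Gamma_i$ is conjugate in $\Omega$ to an
element of the other.
\end{theorem}

\subsection{Elementwise conjugate subgroups}
Subgroups $H_1,H_2$ of a finite group $G$ are \emph{elementwise conjugate}
\cite{LMNR} if they meet the same conjugacy classes of $G$.

\begin{corollary}\label{converse}
Let $X_1$ be transcendental. Then $L(X_1)=L(X_2)$ if and only if there are
a cocompact discrete group $\Omega\subset PGL_2(\R)$ and a finite quotient
$G$ of $\Omega$ such that, up to conjugacy in $PGL_2(\R)$, the groups
$\Gamma_1,\Gamma_2$ are the preimages of elementwise conjugate subgroups
of $G$.
\end{corollary}

\begin{proof}
Take $N=1$ in Theorem \ref{main}, and divide $\Omega$ by the normal core of
$\Gamma_1\cap\Gamma_2$. The converse is clear.
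\end{proof}

\begin{remark}
Laplace isospectral surfaces have the same lengths \cite{H}, so the
corollary applies to them.
\end{remark}

\subsection{Chains of geodesics}
Represent the endpoints of an oriented geodesic $\alpha$ by vectors
$\alpha^\pm\in\R^2$. Let $\Pi^\pm_\alpha$ be the complementary projections
onto the lines $\R\alpha^\pm$, and put
$E_\alpha(z)=e^z\Pi_\alpha^++e^{-z}\Pi_\alpha^-$.

\begin{defn}
A \emph{chain} of period $r$ and holonomy $\gamma\in SL_2(\R)$ is a
sequence $(\alpha_i)_{i\in\Z}$ of oriented geodesics such that
$\alpha_{i+r}=\gamma\alpha_i$, and such that $\alpha_i$ and $\alpha_{i+1}$
have no common endpoint.
\end{defn}

\begin{lemma}\label{chain}
Let $(\alpha_j)$ be a chain of period $M\geq4$ and holonomy $\gamma$, and
$(\beta_i)$ a chain of period $r$ and holonomy $\gamma'$. Suppose that
\[
\tr\big(E_{\beta_1}(c_1)\cdots E_{\beta_r}(c_r)\gamma'\big)
=\pm\tr\big((E_{\alpha_1}(z_1)\cdots E_{\alpha_M}(z_M)\gamma)^N\big)
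\]
for non-zero real linear forms $c_i$ in $z_1,\dots,z_M$. Then some
$h\in PGL_2(\R)$ carries every $\alpha_j$ to one of the $\beta_i$, up to
orientation, and satisfies $h\gamma^Nh^{-1}=\gamma'^{\pm1}$ in $PGL_2(\R)$.
\end{lemma}

\begin{proof}
All the traces $\tr(\Pi^\pm_{\beta_1}\cdots\Pi^\pm_{\beta_r}\gamma')$ are
non-zero, and a vertex of the zonotope $\sum[-c_i,c_i]$ comes from a single
choice of signs. So this zonotope is the Newton polytope of the left side.
That of the right side is $[-N,N]^M$. Hence each $c_i$ is a multiple of one
variable, and a positive multiple after reorienting $\beta_i$. The multiples
of $z_j$ add up to $Nz_j$. Extend $c_i$ and $z_j$ periodically. Call a
maximal string of consecutive factors in the variable $z_j$ a
\emph{$j$-segment}.

Fix $j$ and signs $\ve_l$ for $l\neq j,j+1$, and compare the coefficients
of $\prod e^{N\ve_lz_l}$. On the right we get a non-zero multiple of $F^N$,
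where
\[
F=\alpha_{j-1}^{-\ve_{j-1}}\wedge
E_{\alpha_j}(z_j)E_{\alpha_{j+1}}(z_{j+1})\,\alpha_{j+2}^{\ve_{j+2}}.
\]
On the left we get a product of similar matrix coefficients, one for each
maximal string of factors in the two variables $z_j,z_{j+1}$.

Up to a monomial, $F=A_0+A_1x+A_2y+A_3xy$ with $x=e^{2z_j}$ and
$y=e^{2z_{j+1}}$. Here all $A_i\neq0$ and $A_0A_3\neq A_1A_2$. By
Eisenstein's criterion $F$ is irreducible in $x^{1/q},y^{1/q}$ for every
$q$. It is therefore prime in the group algebra of any finitely generated
group of real exponents containing $\Z^2$. Each matrix coefficient on the
left has a non-trivial Newton polytope centred at $0$, so it is a constant
times $F^e$ with $e\geq1$. In particular, each of the strings involves both
variables.

Thus every $j$-segment has a $(j-1)$-segment on one side and a
$(j+1)$-segment on the other. Inverting the product on the left if
necessary, we may assume that $j$ increases. Each string then consists of
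two segments, with products $R(z_j)$ and $R'(z_{j+1})$, and its coefficient
has the form
\[ R(z_j)^{-1}\beta^{\pm}\wedge R'(z_{j+1})\beta'^{\pm}. \]
This is a sum of two products of a function of $z_j$ and a function of
$z_{j+1}$. Since $F^e$ needs $e+1$ such products, $e=1$. It follows that the
coordinates of both vectors $R'(z)\beta'^\pm$ are combinations of
$e^{\pm z}$.

So $R'(z)=e^zP+e^{-z}Q$, where $P$ and $Q$ are the products of the
$\Pi^+_{\beta_i}$ and of the $\Pi^-_{\beta_i}$ over the segment. They have
rank one and $P+Q=1$, so they are complementary projections. Their images
and kernels show that $R'=E_\beta$, where $\beta$ is both the first and the
last geodesic of the segment. Replace each segment by this one factor. After
reindexing we have $r=NM$ and $c_i=z_i$.

Taking the extreme coefficients in $z_{i+1}$ as well, we find that
$\beta_{i-1}^\ve\wedge E_{\beta_i}(z)\beta_{i+1}^{\ve'}$ is proportional to
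$\alpha_{i-1}^\ve\wedge E_{\alpha_i}(z)\alpha_{i+1}^{\ve'}$, for all signs
$\ve,\ve'$. In a coordinate with $\alpha_i^-=0$ and $\alpha_i^+=\infty$, the
latter vanishes when $e^{2z}=\alpha_{i-1}^\ve/\alpha_{i+1}^{\ve'}$. Hence
some $h_i\in PGL_2(\R)$ maps $(\alpha_{i-1},\alpha_i,\alpha_{i+1})$ to
$(\beta_{i-1},\beta_i,\beta_{i+1})$. Since $h_i$ and $h_{i+1}$ agree at four
points, $h_i=h$ is independent of $i$. Both $h\gamma^Nh^{-1}$ and $\gamma'$
map $\beta_i$ to $\beta_{i+NM}$, so they are equal.
\end{proof}

\subsection{A reduction}
The dynamical statement behind Theorem \ref{main} is the following.

\begin{theorem}\label{ground}
Under the hypotheses of Theorem \ref{main}, there are a defect
$D=\ell_\eta-\kappa d_p$ and finite sets
$\sE_i\subset\Gamma_i\setminus\{1\}$ such that, for $i=1,2$:
\begin{enumerate}
\item some $a\in\Gamma_i$ has $D(a)=0$ and $d_p(a)>0$;
\item for every $R$, the elements of $\Gamma_i$ with $D\leq R$ are conjugate
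to members of finitely many families
$\{u_1^{k_1}h_1\cdots u_r^{k_r}h_r:k\in\Z^r\}$, with $u_j\in\sE_i$ and
$h_j\in\Gamma_i$.
\end{enumerate}
\end{theorem}

\begin{proposition}
Theorem \ref{ground} implies Theorem \ref{main}.
\end{proposition}

\begin{proof}
Take $a\in\Gamma_1$ as in (1). Let $\sP_1$ be the set of axes of the
$\Gamma_1$-conjugates of $a$, and $\sP_2$ the set of axes of the
$\Gamma_2$-conjugates of elements of $\sE_2$.

We claim that for every finite $\sP\subset\sP_1$ and every
$\gamma\in\Gamma_1$, there is $h\in PGL_2(\R)$ with
\begin{equation}\label{claim}
h\sP\subset\sP_2,\qquad h\gamma^Nh^{-1}\in\Gamma_2 .
\end{equation}
Choose conjugates $a_1,\dots,a_M$ of $a$, with $M\geq4$, whose axes
$\alpha_j$ include $\sP$ and form one period of a chain with holonomy
$\gamma$. Put $\gamma(n)=a_1^{n_1}\cdots a_M^{n_M}\gamma$.

Two elements with distinct axes have no common eigenvector under $\rho$ or
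under $\rho_t$, because their commutator does not have trace $2$. So the
leading term of the trace of $\gamma(n)$, as all $n_j\to\infty$, has a
non-zero coefficient, both at $p$ and at each real $t$. Hence
$D(\gamma(n))=\sum n_jD(a)+O(1)=O(1)$ when all $n_j$ are large.

By (\ref{partner}) and (2), for each such $n$ some member of finitely many
families in $\Gamma_2$ satisfies
\[ \tr^2(u_1^{k_1}h_1\cdots u_r^{k_r}h_r)=\tr^2(\gamma(n)^N). \]
By Theorem \ref{laurent} the solutions $(n,k)$ form finitely many cosets.
Project them to $\Z^M$, and let $Q$ be a common multiple of the finite
indices that occur. The large elements of $Q\Z^M$ are not covered by
finitely many cosets of infinite index. So one projection of finite index
meets $Q\Z^M$, and then contains it.

The equation therefore holds on all of $Q\Z^M$, with $k$ an affine function
of $n$. Put $z=n\ell(a)/2$. Real exponential sums which agree on a lattice
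are identical. We obtain an identity as in Lemma \ref{chain}, with
$\beta_i\in\sP_2$ and $\gamma'\in\Gamma_2$. Repeatedly delete factors with
$c_i=0$ and merge cyclically adjacent factors with the same axis. At least
$M$ factors remain, since the right side depends on $M$ variables. Distinct
members of $\sP_2$ have no common endpoint, so we arrive at a chain. Lemma
\ref{chain} gives (\ref{claim}).

Now fix two distinct axes in $\sP_1$. Since $\sP_2$ is locally finite and
$\Gamma_2$ is cocompact, the isometries which carry both into $\sP_2$ form
finitely many cosets $\Gamma_2h$. Hence there is a finite
$\sP\subset\sP_1$ such that $h\sP\subset\sP_2$ implies
$h\sP_1\subset\sP_2$. For such an $h$, the set $h\Gamma_1$ lies in those
finitely many cosets. So $h\Gamma_1h^{-1}\cap\Gamma_2$ has finite index in
$h\Gamma_1h^{-1}$. Being a lattice, it has finite index in $\Gamma_2$ too.

After a conjugation, $\Gamma_1$ and $\Gamma_2$ thus have the same
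commensurator $\Omega$. It is discrete by Margulis' theorem
\cite[Chapter IX]{M}, as $\Gamma_1$ is not arithmetic. With $\sP$ as above,
the element $h$ in (\ref{claim}) lies in $\Omega$ for every $\gamma$. The
same argument applies with the two groups exchanged.
\end{proof}

In Section \ref{aubry} we set up the symbolic dynamics. The remaining
sections prove Theorem \ref{ground}.

\section{Aubry sets and codings}\label{aubry}

\subsection{Words and graphs}
Let $\Sigma$ be the two-sided shift defined by a finite set of letters and
allowed transitions $a\to a'$, with shift map $\sigma$. A word $b$ is
\emph{closed} if its repetition $b^\infty$ lies in $\Sigma$. We write
$S_n\phi=\sum_{i=0}^{n-1}\phi\circ\sigma^i$ and
$\phi(b)=S_{|b|}\phi(b^\infty)$. The \emph{factors of $b$} are the words
occurring in $b^\infty$.

Let $\sC\subset\Sigma$ be closed and invariant. Its \emph{Rauzy graph}
$G_n(\sC)$ has as vertices the words of length $n$ occurring in $\sC$, and
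as edges those of length $n+1$. Let $s_n(\sC)$ be the number of edges minus
the number of vertices. The \emph{extension graph} of a word $W$ is the
bipartite graph on the letters which can precede $W$ and those which can
follow it, with an edge for each $aWa'$ occurring in $\sC$. Let $d^-(W)$ and
$d^+(W)$ be the sizes of its two sides, and $e(W)$ its number of edges.
Counting gives (compare \cite{Ca})
\begin{equation}\label{count}
\begin{split}
s_n&=\sum_{|W|=n}(d^-(W)-1)=\sum_{|W|=n}(d^+(W)-1),\\
\sum_{a'}(d^-(Wa')-1)&=e(W)-d^+(W).
\end{split}
\end{equation}
If the extension graph is a forest, the last quantity is at most
$d^-(W)-1$, with equality exactly for a tree. So if all extension graphs in
length $n$ are forests, then $s_{n+1}\leq s_n$, with equality exactly when
all are trees.

\subsection{Aubry sets}
A function $\phi$ on $\Sigma$ is \emph{H\"older} if
$|\phi(x)-\phi(y)|\leq K\theta^n$ whenever $x_i=y_i$ for $0\leq i<n$. Here
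$\theta<1$ is fixed. Such a function depends only on the future
$x_0x_1\cdots$. It is \emph{normalized} if $\inf_b\phi(b)/|b|=0$.

\begin{defn}
The \emph{Aubry set} $\sA(\phi)$ of a normalized function is the set of
limits of sequences $b_j^\infty$ with $\phi(b_j)\to0$.
\end{defn}

It is closed and invariant. By compactness, for each $m$ the factors of
length $m$ of a closed word with small enough $\phi(b)$ all occur in
$\sA(\phi)$. In particular, every edge of $G_n(\sA(\phi))$ lies on a
directed cycle.

If $\phi$ is H\"older and all $\phi(b)\geq0$, then $S_n\phi\geq-K$. Indeed,
by repeatedly cutting at the last return to the first letter, any word
splits into a bounded number of closed words and single letters. Put
\begin{equation}\label{subaction}
u(x)=\inf_WS_{|W|}\phi(Wx_0x_1\cdots),\qquad
\hat\phi=\phi+u-u\circ\sigma,
\end{equation}
where $W$ runs over the possibly empty words that can precede $x_0$. Then
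$\hat\phi\geq0$, and the H\"older norm of $u$ is bounded in terms of that of
$\phi$. If $\phi$ is normalized, every non-negative continuous function
cohomologous to $\phi$ vanishes on $\sA(\phi)$.

\begin{lemma}\label{stable}
Let $\phi$ be H\"older and normalized. Then $\sA(\phi)$ is non-empty.
Suppose that it has zero entropy. Let $\Sigma_m$ be the set of sequences
whose factors of length $m$ all occur in $\sA(\phi)$.
\begin{enumerate}
\item In one period of a closed word $b$, at most $K_m\phi(b)$ positions
begin a factor of length $m$ that does not occur in $\sA(\phi)$.
\item If $\phi'$ is normalized and close enough to $\phi$ in the H\"older
norm, then $\sA(\phi')\subset\Sigma_m$. The restriction of $\phi'$ to
$\Sigma_m$ is normalized, with the same Aubry set.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\hat\phi\geq0$ be any H\"older function cohomologous to $\phi$, and let
$\sZ$ be the union of the orbits on which it vanishes. Since $\phi$ is
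normalized, $\sZ$ carries an invariant measure. Closing up returns shows
that the recurrent points of $\sZ$ lie in $\sA(\phi)$. So $\sA(\phi)$ is
non-empty, and under our hypothesis $\sZ$ has zero entropy.

A simple cycle $b$ of $G_n(\sZ)$ then has $\phi(b)\leq e^{o(n)}\theta^n$.
Fix $n$ so large that each edge on a cycle of $G_n(\sZ)$ has all its factors
of length $m$ in $\sA(\phi)$.

By compactness, a factor of length $n+1$ that does not occur in $\sZ$ forces
$\hat\phi\geq c$ within a bounded distance. Between two such factors, $b$
follows a path in $G_n(\sZ)$, and this path uses each edge that lies on no
cycle at most once. This proves (1).

For (2), let $\phi_j\to\phi$. Along a subsequence, the functions
$\hat\phi_j$ of (\ref{subaction}) converge uniformly to some $\hat\phi$ as
above. Then $G_n(\sA(\phi_j))\subset G_n(\sZ)$ for large $j$. All its edges
lie on cycles, so $\sA(\phi_j)\subset\Sigma_m$. Closed words with small
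$\phi_j(b)$ then lie in $\Sigma_m$, which gives the last assertion.
\end{proof}

\subsection{Codings}
A \emph{coding} is a shift $\Sigma$ in which each letter $a$ carries an
element $g_a$ of $\Gamma_1$ or $\Gamma_2$, and two disjoint closed arcs
$I_a^\pm\subset\partial\mathbb H$. Letters joined by a transition belong to
the same group. Writing $g_W$ for the product along $W$, we require that
$\log\|g_W\|\geq c|W|-K$. Each $x\in\Sigma$ then defines a quasi-geodesic
with endpoints $x^\pm=g_{x_0}(\sigma x)^\pm$, and we require that
$x^\pm\in I^\pm_{x_0}$.

The coding is \emph{separated} if, for every letter $a$:
\begin{itemize}
\item the sets $\{x^-:x_{-1}x_0=a'a\}$, for $a'\to a$, lie in pairwise
disjoint closed subarcs of $I_a^-$;
\item the sets $\{x^+:x_0x_1=aa'\}$, for $a\to a'$, lie in pairwise disjoint
closed subarcs of $I_a^+$.
\end{itemize}
These arcs order the predecessors and the successors of each letter.
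Separation is preserved on passing to a higher block presentation. It is
also preserved on replacing each letter $a$ by a string of new letters with
labels $1,\dots,1,g_a$.

\begin{theorem}[Adler--Flatto \cite{AF}; see also \cite{AK}]\label{af}
Every surface group has an irreducible coding in which
\[
I_a^+=\bigcup_{a\to a'}g_aI^+_{a'},\qquad
I_a^-=\bigcup_{a'\to a}g_{a'}^{-1}I^-_{a'},
\]
the arcs in each union having disjoint interiors. Call $\gamma\neq1$ a
\emph{boundary element} if a conjugate of $\gamma$ fixes an endpoint of some
$I_a^\pm$. Every other $\gamma\neq1$ is conjugate to $g_b$ for a closed
word $b$.
\end{theorem}

Up to conjugacy and powers there are finitely many boundary elements. An
automorphism of the group, together with its boundary homeomorphism,
transports such a coding to another one.

For real $|t|\leq1/2$, let $e_t^\pm(x)\in\R^2$ be unit vectors representing
the endpoints $x^\pm$ for $\rho_t$. Put
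\[
\psi_t(x)=2\log\|\rho_t(g_{x_0})e_t^+(\sigma x)\|,\qquad
\psi_\eta=\sum\eta(t)\psi_t .
\]
These functions are H\"older, uniformly in $t$, and $\psi_t(b)=\ell_t(g_b)$.
We write $\ell_t(b)$ for this number, and use $d_p(b)$ and $D(b)$ similarly.
Put $\lambda_t(W)=S_{|W|}\psi_t(x)$, for some $x$ beginning with $W$. Up to
a bounded error it is independent of $x$ and comparable to $|W|$.

\subsection{The twist}
If $x_0=y_0$, let $[x,y]$ have the past of $x$ and the future of $y$. Put
\[
\Xi_\phi(x,y)=\sum_{i<0}\big(\phi(\sigma^i[x,y])+\phi(\sigma^i[y,x])
-\phi(\sigma^ix)-\phi(\sigma^iy)\big).
\]
Constants and coboundaries contribute nothing. Replace $\phi$ by $\hat\phi$
and truncate the series. We find that if $\hat\phi\leq\delta$ on the orbits
of $x$ and $y$, then
\begin{equation}\label{twistineq}
\Xi_\phi(x,y)\geq-K\sqrt\delta .
\end{equation}
In particular, $\Xi_\phi\geq0$ on $\sA(\phi)$.

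Write $\Xi_t$ and $\Xi_\eta$ for $\phi=\psi_t$ and $\phi=\psi_\eta$. The
series telescopes, and we get, omitting the index $t$,
\[
\Xi_t(x,y)=2\log\left|
\frac{(e^-(x)\wedge e^+(y))(e^-(y)\wedge e^+(x))}
{(e^-(x)\wedge e^+(x))(e^-(y)\wedge e^+(y))}\right| .
\]
Let $\Sigma$ be separated. Say that $x$ and $y$ \emph{meet along} a word $W$
of length $n\geq1$ if both spell $W$ in positions $0,\dots,n-1$, and they
differ in positions $-1$ and $n$. The Pl\"ucker relation gives
$\Xi_t=2\log|1+\ve\chi_t|$, where
\begin{equation}\label{chi}
\chi_t=\frac{|e^-(x)\wedge e^-(y)|\,|e^+(\sigma^nx)\wedge e^+(\sigma^ny)|}
{|e^-(x)\wedge e^+(x)|\,|e^-(y)\wedge e^+(y)|}\;
e^{-(S_n\psi_t(x)+S_n\psi_t(y))/2}.
\end{equation}
The sign $\ve=\ve(x,y)$ is $-1$ if the two geodesics cross, and $+1$
otherwise. All four wedge products are bounded away from zero. So for long
$W$ the twist $\Xi_t$ has sign $\ve$ and size $\asymp e^{-\lambda_t(W)}$.

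The sign $\ve$ is the product of a sign comparing $x_{-1}$ with $y_{-1}$ and
a sign comparing $x_n$ with $y_n$, in the orders given by the arcs. A
bipartite graph drawn between two parallel lines without crossings has no
cycle. This proves:

\begin{lemma}\label{forest}
If $\ve(x,y)$ is the same for all pairs in $\sC$ meeting along $W$, then the
extension graph of $W$ in $\sC$ is a forest.
\end{lemma}

\begin{proposition}\label{dense}
Let $\Sigma$ be a separated coding, and $I\subset(-\frac12,\frac12)$ an open
interval. Assume that $\partial_t\ell_t(b)\geq c|b|$ for all $t\in I$ and all
closed words $b$. For a weight $\eta$ supported in $I$, let $\phi_\eta$ be
$\psi_\eta$ normalized by subtracting a constant, and put
$\sA(\eta)=\sA(\phi_\eta)$. Then:
\begin{enumerate}
\item $\sA(\eta)$ has zero entropy if $\eta\neq0$;
\item the weights with $\sA(\eta)$ finite are dense among those supported
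in $I$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of (1)]
For $t'<t$ in $I$, the hypothesis gives
\begin{equation}\label{dominate}
\lambda_t(W)-\lambda_{t'}(W)\geq c(t-t')|W|-K .
\end{equation}
Let $t_\eta$ be the least point of the support of $\eta$. For pairs meeting
along a long word, $\Xi_\eta=\eta(t_\eta)\Xi_{t_\eta}(1+o(1))$. Since
$\Xi_\eta\geq0$ on $\sA(\eta)$, Lemma \ref{forest} and (\ref{count}) show
that $s_n(\sA(\eta))$ is bounded.
\end{proof}

Part (2) is proved in Sections \ref{reverse} and \ref{descent}.

\section{Proof of Theorem \ref{ground}: passing to a separated coding}
Here we deduce Theorem \ref{ground} from Proposition \ref{dense}.

\subsection{A first defect}
Each $t\mapsto\ell_t(\gamma)$, $\gamma\neq1$, is positive and harmonic on
$\Delta$. So $\ell_t\asymp\ell_0$ and $|\partial_t^2\ell_t|\leq K\ell_0$ for
real $|t|\leq1/2$. Replacing $t$ by $-t$ if necessary, some $\gamma_0$ has
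$\partial_t\ell_t(\gamma_0)|_{t=0}=4c_0\ell_0(\gamma_0)$ with $c_0>0$.

Choose an open interval $I\ni0$ on which every $\partial_t\ell_t(\gamma)$
varies by at most $c_0\ell_0(\gamma)$. Fix $\tau\in I$ with $\tau>0$, and
put $C=\sup\ell_\tau/\ell_0$, taken over both groups. Then
$C\geq1+3c_0\tau$, and
\begin{equation}\label{slope}
\ell_\tau(\gamma)\geq(C-c_0\tau)\ell_0(\gamma)\ \Longrightarrow\
\partial_t\ell_t(\gamma)\geq c_0\ell_0(\gamma)\ \text{ on }I .
\end{equation}

By Thurston's theorem (\cite{T}, see also \cite{GK}), the closed geodesics
with $\ell_\tau/\ell_0=C>1$ are leaves of a geodesic lamination. So there
are finitely many, up to powers. Transport the codings of Theorem \ref{af}
by high powers of pseudo-Anosov automorphisms, so that
$\ell_\tau/\ell_0<C$ for all boundary elements. Let $\Sigma$ be the disjoint
union of these codings of $\Gamma_1$ and $\Gamma_2$.

Let $\Phi$ be harmonic on $B\setminus\{0,\tau\}$, with opposite logarithmic
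poles at $0$ and $\tau$. If $F\in\C(B)$ has no zero or pole in $\Delta$,
Green's formula gives
\[
\big|\log|F(\tau)/F(0)|\big|=\Big|\sum_q\ord_q(F)\Phi(q)\Big|\leq K\deg F.
\]
Taking $F=\tr\rho(\gamma^n)$ and letting $n\to\infty$, we get
$\ell_\tau-\ell_0\leq K\sum_pd_p$. Hence there are a point $p$ and a sequence
of elements along which $\ell_\tau/\ell_0\to C$ and $d_p\geq c\ell_0$. Write
$d=d_p$. For small $\beta>0$ put
\[
\eta^0=(C+\beta)\delta_0-\delta_\tau,\qquad
\kappa_0=\inf\ell_{\eta^0}/d,\qquad D_0=\ell_{\eta^0}-\kappa_0d .
\]
Then $\ell_{\eta^0}\geq\beta\ell_0$ and $0<\kappa_0\leq K\beta$. So $D_0$
differs from $C\ell_0-\ell_\tau$ by at most $K\beta\ell_0$. Fix $\beta$ so
small that $D_0>0$ on the boundary elements, and that
$D_0(\gamma)\leq\frac12c_0\tau\ell_0(\gamma)$ implies the inequalities in
(\ref{slope}). Note that $\inf_bD_0(b)/|b|=0$.

\subsection{A H\"older majorant for the length in the tree}

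\begin{lemma}\label{majorant}
There is a H\"older function $H\geq0$ on $\Sigma$ such that $H(b)\geq d(b)$
for all $b$, and $\phi=\psi_{\eta^0}-\kappa_0H$ is normalized. Define
$\Sigma_m$ from $\sA(\phi)$ as in Lemma \ref{stable}. For large $m$ there is
a locally constant $r:\Sigma_m\to\Z$ with
\[ H(b)=d(b)=r(b)\geq c|b|\qquad\text{whenever }b^\infty\in\Sigma_m . \]
\end{lemma}

\begin{proof}
Let $o$ be the standard vertex of the tree at $p$, and put
$\psi=\psi_{\eta^0}/\kappa_0$.

The closed words with a given first letter form a non-elementary semigroup.
By Burnside's theorem, four of them, say $b_1,\dots,b_4$, span
$M_2(\C(B))$. Given a word $W$ with this first letter, choose $V$ of bounded
length such that $WV$ is closed. The trace form is non-degenerate, so
$\dist(o,g_Wo)\leq\max_jd(WVb_j)+K$. Since $d(b)\leq\psi(b)$, we get
\[ \dist(o,g_Wo)\leq S_{|W|}\psi(x)+K \]
for every $x$ beginning with $W$. Hence the function
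\[
F_x(y)=\sup_W\big(\dist(y,g_W^{-1}o)-S_{|W|}\psi(Wx_0x_1\cdots)\big)
\]
on the tree is finite, with $W$ as in (\ref{subaction}). It depends on $x$
in a H\"older way, for the uniform norm.

A finite function $F=\sup_i(\dist(\cdot,y_i)-r_i)$ on a complete tree has
the form $\mu+\dist(\cdot,\pi)$. To see this, put
$2\mu=\sup_{i,j}(\dist(y_i,y_j)-r_i-r_j)$. The balls of radius $r_i+\mu$
about the $y_i$ meet pairwise, so they have a common point $\pi$. This gives
$F\leq\mu+\dist(\cdot,\pi)$. If $(i,j)$ nearly attains the supremum, then
$\pi$ is close to the segment $[y_i,y_j]$ and to the boundaries of both
balls. From any point, the geodesic to $y_i$ or that to $y_j$ passes close
to $\pi$. This gives the reverse inequality.

Write $F_x=\mu(x)+\dist(\cdot,\pi(x))$. Both $\mu$ and $\pi$ are H\"older,
because $|\mu-\mu'|+\dist(\pi,\pi')\leq\sup|F-F'|$. Define points $\pi_n(x)$,
$n\in\Z$, by $\pi_0=\pi$ and $\pi_{n+1}(x)=g_{x_0}\pi_n(\sigma x)$. We have
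$F_{\sigma x}(g_{x_0}^{-1}y)\geq F_x(y)-\psi(x)$. Taking $y=\pi_1(x)$ gives
\[ \dist(\pi_0,\pi_1)\leq\psi^*:=\psi+\mu\circ\sigma-\mu . \]

Since $\psi(b)\geq c|b|$, we can choose $k$ with $S_k\psi^*\geq10$. Let
$q_n$ be the midpoint of $[\pi_n,\pi_{n+k}]$, and put
\[
H=\frac1k\dist(q_0,q_k),\qquad\bar\psi=\frac1{2k}S_{2k}\psi^* .
\]
Then $H\leq\bar\psi$, and $\bar\psi$ is cohomologous to $\psi$. For
$x=b^\infty$ and $0\leq i<k$, the polygon $q_i,q_{i+k},\dots,q_{i+k|b|}$
joins $q_i$ to $g_b^kq_i$. So its length is at least $k\,d(b)$. Summing over
$i$ gives $H(b)\geq d(b)$. Thus $0\leq\phi(b)\leq D_0(b)$, and $\phi$ is
normalized.

The function $\bar\psi-H$ vanishes on $\sA(\phi)$, so it is less than
$1/(2k)$ on $\Sigma_m$ for large $m$. There each segment
$[\pi_n,\pi_{n+k}]$ has length at least $9$, and it overlaps
$[\pi_{n+k},\pi_{n+2k}]$ by less than $1/4$. So the points $q_{i+jk}$,
$j\in\Z$, lie in order on a geodesic line $l(x)$. This line stays at a
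bounded distance from the $\pi_n$, so it does not depend on $i$. The polygons
above are now geodesic, and $H(b)=d(b)\geq c|b|$.

Finally, let $r(x)$ be the signed distance along $l(x)$ from the projection
of $o$ to that of $g_{x_0}o$. It is an integer, and $r(b)=d(b)$. It is
locally constant, because a bounded part of $l(x)$ is unchanged when distant
points $\pi_{\pm n}$ move slightly.
\end{proof}

\subsection{Conclusion}
No $x\in\sA(\phi)$ has $x^+$ at an endpoint of $I^+_{x_0}$. Otherwise, by
Theorem \ref{af}, the same holds for $\sigma x$, and $(x_0,x^+)$ determines
$x_1$. Then $x$ ends in a periodic word $b$ for which $g_b$ is a boundary
element. But $b^\infty\in\sA(\phi)$ gives $D_0(b)=\phi(b)=0$, a
contradiction. The same argument applies to $x^-$.

For large $m$, the shift $\Sigma_m$ in a higher block presentation is
therefore a separated coding. On it $D_0(b)/|b|$ is as small as we wish, so
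(\ref{slope}) applies.

Choose $k'$ with $S_{k'}r\geq1$. After a shift and a further block
presentation, this function depends on $x_0$ alone. Replace each letter by a
string of that length. We get a separated coding $\Sigma'$, with the same
closed orbits, in which
\[ |b|=k'd(b). \]
It satisfies the hypothesis of Proposition \ref{dense}. The set
$\sA(\eta^0)\subset\Sigma'$ corresponds to $\sA(\phi)$, which therefore has
zero entropy.

By Proposition \ref{dense}(2), choose $\eta$ close to $\eta^0$ with
$\sA(\eta)\subset\Sigma'$ finite. On $\Sigma$ put
$\kappa=\inf_b\ell_\eta(b)/H(b)$ and $\phi'=\psi_\eta-\kappa H$. The ratio
$\ell_\eta/\ell_{\eta^0}$ is uniformly close to $1$. So $\kappa$ is close to
$\kappa_0$, and $\phi'$ is normalized and close to $\phi$. By Lemma
\ref{stable}(2), the set $\sA(\phi')$ lies in $\Sigma_m$ and corresponds to
$\sA(\eta)$. It is thus a non-empty finite union of periodic orbits.

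Put $D=\ell_\eta-\kappa d$, so that $D(b)\geq\phi'(b)$ for all $b$. A periodic
orbit in $\sA(\phi')$ gives an element with $D=0$ and $d>0$ in one of the
groups. By (\ref{partner}) there is such an element in the other group too.
This is (1).

Let $\sE_i$ consist of the $g_b\in\Gamma_i$ with $b$ primitive and
$b^\infty\in\sA(\phi')$. Apply Lemma \ref{stable}(1) to $\phi'$, with $m$ so
large that a factor of length $m-1$ determines a point of $\sA(\phi')$. It
shows that a closed word with $D(b)\leq R$ consists of boundedly many
stretches along these periodic orbits and boundedly many other letters.
Also $D>0$ on the boundary elements when $\eta$ is close to $\eta^0$, so only
finitely many of their conjugacy classes have $D\leq R$. This is (2).
\qed

\section{Reversing the twist}\label{reverse}
We turn to Proposition \ref{dense}(2). Fix a weight $\eta^0\neq0$ supported
in $I$. By part (1) and Lemma \ref{stable}(2), we may shrink $\Sigma$ so that
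it has at most $K\theta^{-m/2}$ words of length $m$.

Let $t_0=t_{\eta^0}$, and fix $t_1<t_0$ in $I$. For a large integer $T$ put
\[ \eta^T=\eta^0\pm e^{-T}\delta_{t_1}, \]
with the sign opposite to that of $\eta^0(t_0)$. From now on, constants are
independent of $T$.

\subsection{A graph of bounded complexity}

\begin{lemma}\label{graph}
There are constants $K_0,K_2$ and, for large $T$, a subgraph $G^T$ of
$G_{n}(\Sigma)$, where $n=K_0T$, with the following properties.
\begin{enumerate}
\item The components of $G^T$ are strongly connected. It has $O(T)$ edges and
a bounded number of branch vertices.
\item In a component which is not itself a cycle, every cycle has length at
least $cT$.
\item If $\|\eta-\eta^T\|\leq e^{-K_2T}$, then $G_n(\sA(\eta))\subset G^T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\omega(W)=\lambda_{t_0}(W)-\lambda_{t_1}(W)$. Fix large constants $n_0$
and $R$. Call a word of length at least $n_0$ \emph{early} if
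$\omega(W)\leq T-R$, and \emph{late} if $\omega(W)\geq T+R$. For a pair
meeting along such a word, $|\Xi_{\eta^T}|\geq ce^{-\lambda_{t_0}(W)}$. The
sign of $\ve\,\Xi_{\eta^T}$ is that of $\eta^0(t_0)$ for early words, and the
opposite for late words. By (\ref{dominate}) we can choose an integer $K_0$
such that words of length at least $n/2$ are late.

Let $\sB$ be the closure of the set of $b^\infty$ with
$\phi_{\eta^T}(b)\leq e^{-K_1T}$, and put $G^T=G_n(\sB)$. Take $K_1$ large.
By (\ref{twistineq}), $\Xi_{\eta^T}>0$ for pairs in $\sB$ meeting along an
early or late word of length at most $n$. So $\ve$ has one value for early
words and the opposite value for late words. The extension graphs of these
words are forests.

By (\ref{dominate}), any word has boundedly many prefixes which are neither
early nor late. At such a prefix $W$, the sum $\sum_{a'}(d^-(Wa')-1)$ is at
most $d^-(W)-1$ times the number of letters. At the other prefixes it is at
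most $d^-(W)-1$. Hence $s_m(\sB)\leq K$ for $m\leq n$, which gives (1).

For (2), take a simple cycle $b$ in such a component. Some edge outside the
cycle enters it, and some edge outside it leaves it. So for every $m<n$ in
one residue class modulo $|b|$, there is a factor $aWa'$ of $b$, with
$|W|=m$, such that $\bar aWa'$ and $aW\bar a'$ occur in $\sB$ for some
$\bar a\neq a$ and $\bar a'\neq a'$. These four letters, and the first and
last letters of $W$, do not depend on $m$. Neither does the sign $\ve$ of
this pair. If $|b|<cT$, then $W$ can be chosen early and can be chosen late,
a contradiction.

For (3), let $m=K_3T$ with $K_3$ large. Each edge of $G_n(\sA(\eta))$ is a
factor of a simple cycle $b$ of $G_m(\sA(\eta))$. We have
$|b|\leq K\theta^{-m/2}$ and $\phi_\eta(b)\leq K|b|\theta^m$. Therefore
\[
\phi_{\eta^T}(b)\leq K\theta^{m/2}+K\theta^{-m/2}e^{-K_2T}\leq e^{-K_1T}
\]
if $K_2$ is large.
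\end{proof}

Let $\Sigma^T$ be the set of bi-infinite paths in the components of $G^T$
which are not cycles. If it is empty for infinitely many $T$, we are done.
For $\eta$ as in (3), the set $\sA(\eta)\cap\Sigma^T$ is either empty or the
Aubry set of $\eta$ computed within $\Sigma^T$. So \emph{it suffices to find,
for arbitrarily large $T$, such an $\eta$ whose Aubry set within $\Sigma^T$
is finite.}

\subsection{The limiting shift}
Fix a non-principal ultrafilter on the integers $T$. Limits in $T$, and the
words ``almost all $T$'', refer to it.

The graph of $\Sigma^T$ consists of boundedly many maximal unbranched paths.
They are joined in the same pattern, and with the same orders at the branch
vertices, for almost all $T$. Call such a path \emph{long} if its length
divided by $T$ has a positive limit, and mark a middle vertex on each long
path. By Lemma \ref{graph}(2), every cycle passes through a marked vertex.

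The paths from one marked vertex to the next are the letters of a shift
$\Sigma^*$ which does not depend on $T$. A letter $e$ has length $\nu(e)$,
an integer depending on $T$ and lying between $cT$ and $KT$. Put
$\nu(x)=\nu(x_0)$, and let $\nu(W)$ be the total length of a word. We again
write $\psi_t(x)$ for the sum of the original $\psi_t$ along the path $x_0$.

Let $\K$ be Robinson's field \cite{LR}. It consists of the real sequences
which are $e^{O(T)}$, modulo those which are $O(e^{-AT})$ for every $A$, both
along the ultrafilter. It is ordered, and complete for the valuation
$v(y)=-\lim T^{-1}\log|y_T|$. Let $k$ be its residue field, and $\F$ the
field of fractions of the group algebra $k[Z^\R]$. The \emph{initial form} of
$y\in\K^*$ is
\[ \ini(y)=\overline{ye^{v(y)T}}\,Z^{v(y)}\in\F^*, \]
where the bar denotes the residue class.

We regard $\nu$ and $\psi_t$ as functions $\Sigma^*\to\K$. They have
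valuation at least $0$. If $x$ and $y$ have the same first $m\geq1$ letters,
then
\begin{equation}\label{variation}
v(\psi_t(x)-\psi_t(y))\geq cm .
\end{equation}
In particular, $\mu_t(e)=\ini(\exp(-\psi_t(x)))$ depends only on $e=x_0$.

For a word $W$ of $\Sigma^*$, extend its path in both directions to the ends
of the first and last long paths. Let $\tilde W$ be the word of $\Sigma$
spelled by the extended path, and put
$\omega_t(W)=\lim\lambda_t(\tilde W)/T$. Then $\omega_t(W)\asymp|W|$, and
$\omega_t$ increases strictly when $W$ is extended. By (\ref{dominate}),
$\omega_t(W)-\omega_{t'}(W)\to\infty$ with $|W|$, when $t'<t$.

\begin{lemma}\label{initial}
If $x,y\in\Sigma^*$ meet along $W$, then
\[
v(\Xi_t(x,y))=\omega_t(W),\qquad
\ini\Xi_t(x,y)=c_t\prod_{e\text{ in }W}\mu_t(e).
\]
Here $c_t$ depends only on $t$ and on the four letters of $x$ and $y$ next to
$W$. The sign $\ve$ of $\Xi_t$ is independent of $t$, and Lemma \ref{forest}
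holds in $\Sigma^*$.
\end{lemma}

\begin{proof}
The twist is that of the underlying sequences in $\Sigma$. These meet along a
word which differs from $\tilde W$ by $o(T)$ letters. This gives the
valuation. The four neighbouring letters determine the underlying sequences
for at least $cT$ steps beyond the places where they part. So they determine
the wedge products in (\ref{chi}), and the parts of the exponential factor
outside $W$, up to a factor $1+O(e^{-cT})$. This gives the initial form.
Finally, $\ve$ is a product of two comparisons as before, the letters of
$\Sigma^*$ being ordered lexicographically.
\end{proof}

\section{Descent on the complexity}\label{descent}

\subsection{Minimal weights}
Call a weight, depending on $T$, \emph{admissible} if it has the form
\[
\eta=\eta^T+\sum_{j=2}^J\pm e^{-A_jT}\delta_{t_j},\qquad
t_1>t_2>\dots>t_J,\quad A_j>K_2,
\]
with $t_j\in I$, and with $t_j$, $A_j$ and the signs independent of $T$. For
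each $T$, normalize $\phi=\psi_\eta-\kappa\nu$ on $\Sigma^*$ by the choice of
$\kappa$. The function $u$ of (\ref{subaction}) is $O(T)$ and satisfies
(\ref{variation}). So we obtain a continuous function
$\hat\phi:\Sigma^*\to\K$ with $\hat\phi\geq0$.

Let $\sA^*(\eta)$ be the set of limits of $b_j^\infty$ with $\phi(b_j)\to0$
in $\K$. As before, $\hat\phi=0$ and $\Xi_\eta\geq0$ on this set, and the
edges of its Rauzy graphs lie on cycles. For each $m$, the factors of length
$m+1$ of $b$ occur in $\sA^*(\eta)$ once $v(\phi(b))$ is large. This has two
consequences, for each fixed $m$.
\begin{itemize}
\item[(a)] If $\eta'=\eta\pm e^{-AT}\delta_t$ with $A$ large, then
$G_m(\sA^*(\eta'))\subset G_m(\sA^*(\eta))$. Indeed,
$v(\phi'(b)-\phi(b))\geq A$ for every $b$.
\item[(b)] For almost all $T$, the real Aubry set $\sA_T\subset\Sigma^*$ of
$\phi$ has $G_m(\sA_T)\subset G_m(\sA^*(\eta))$. Indeed, $G_{m'}(\sA_T)$ is
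one graph for almost all $T$, and its cycles have $v(\phi(b))\geq cm'$.
\end{itemize}

For pairs meeting along long words, the term with index $t_\eta$ dominates
$\Xi_\eta$. So $s_m(\sA^*(\eta))$ is eventually non-increasing. Let $s(\eta)$
be its limit, and call $\eta$ \emph{minimal} if $s(\eta)$ is least among
admissible weights.

If this least value is $0$, then (b) shows that $\sA_T$ is finite for almost
all $T$, and Proposition \ref{dense}(2) is proved. \emph{We assume that it is
positive, and derive a contradiction.}

Let $\eta$ be minimal. Choose $m_1$ such that, for words of length at least
$m_1$, the term with index $t_\eta$ dominates and all extension graphs in
$\sA^*(\eta)$ are trees. A \emph{component} $\sC$ of $\eta$ is the part of
$\sA^*(\eta)$ lying over a connected component of $G_{m_1}$ which is not a
cycle. All $G_m(\sC)$ with $m\geq m_1$ are strongly connected, so this
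notion does not depend on $m_1$.

Given $t<t_\eta$, let $\K_0$ be the closed subfield of $\K$ generated by the
values of $\nu$, $\psi_\eta$ and $\psi_t$. It has a countable dense subfield,
so $v(\K_0^*)$ is countable. Call $A$ \emph{generic} if $A\notin v(\K_0^*)$.

\begin{lemma}\label{perturb}
Let $\sC$ be a component of a minimal weight $\eta$, let $t<t_\eta$, and let
$m\geq m_1$. If $A$ is large and generic, then
$\eta'=\eta\pm e^{-AT}\delta_t$ is minimal. It has a component $\sC'$ with
$G_m(\sC')=G_m(\sC)$, in which all words of length at least $m_1$ have trees
as extension graphs.
\end{lemma}

\begin{proof}
For pairs meeting along $W$, with $|W|\geq m$, the valuations of $\Xi_\eta$
and $e^{-AT}\Xi_t$ depend only on $W$. They are distinct, because $A$ is
generic. So Lemma \ref{forest} applies to $W$ in $\sA^*(\eta')$. With (a) and
(\ref{count}) we get
\[ s(\eta')\leq s_m(\sA^*(\eta'))\leq s_m(\sA^*(\eta))=s(\eta). \]
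By minimality both inequalities are equalities. The first equality says that
these forests are trees. The second says that $G_m(\sA^*(\eta'))$ contains
every vertex of $G_m(\sA^*(\eta))$ with several outgoing edges, together with
all those edges. It therefore contains $G_m(\sC)$.
\end{proof}

\subsection{Integral measures}
An \emph{integral measure} is an integer-valued function $h$ on the words of
$\Sigma^*$ such that $h(W)=\sum_ah(aW)=\sum_{a'}h(Wa')$. A closed word $b$
defines one, by counting occurrences in a period; we write $b(W)$ for it.

For a continuous $\K$-valued function $\varphi$ of the future, put
\[ \langle\varphi,h\rangle=\lim_m\sum_{|W|=m}h(W)\varphi(x_W), \]
where $x_W$ begins with $W$. The limit exists by the ultrametric inequality,
and it vanishes on coboundaries. If $h$ vanishes on the words of length $m$,
then $v(\langle\psi_t,h\rangle)\geq cm$.

Let $\sM(\sC)$ be the group of integral measures supported on the words of
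$\sC$. Integers attached to the two sides of a tree, with equal sums, are the
marginals of a unique integer-valued function on its edges. So for
$m\geq m_1$, every integer circulation on $G_m(\sC)$ extends uniquely to an
element of $\sM(\sC)$.

\begin{lemma}\label{constant}
Let $\sC$ be a component of a minimal weight $\eta$. For each $t<t_\eta$ in
$I$, there is $f(t)\in\K$ such that
$\langle\psi_t,h\rangle=f(t)\langle\nu,h\rangle$ for all $h\in\sM(\sC)$.
\end{lemma}

\begin{proof}
Put
\[
\Theta_\varphi(h_1,h_2)=\langle\varphi,h_1\rangle\langle\nu,h_2\rangle
-\langle\varphi,h_2\rangle\langle\nu,h_1\rangle .
\]
Take $\sC'$ as in Lemma \ref{perturb}. On $\sC'$, the function $\psi_{\eta'}$
is a multiple of $\nu$ plus a coboundary. So
$\Theta_{\psi_\eta}\pm e^{-AT}\Theta_{\psi_t}=0$ on $\sM(\sC')$. Both forms
take values in $\K_0$, and $A$ is generic. Hence $\Theta_{\psi_t}=0$ on
$\sM(\sC')$.

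Every element of $\sM(\sC)$ agrees with an element of $\sM(\sC')$ on the
words of length $m+1$. Therefore $v(\Theta_{\psi_t})\geq cm$ on $\sM(\sC)$.
Now let $m\to\infty$.
\end{proof}

\subsection{The cost of a jump}
Fix a minimal weight $\eta$ and a component $\sC$. A word of $\sC$ is
\emph{left special} if $d^-\geq2$, \emph{right special} if $d^+\geq2$, and
\emph{bispecial} if it is both. There are arbitrarily long bispecial words:
a shortest path in $G_m(\sC)$ from a left special vertex to a right special
vertex spells one.

By (\ref{count}), the number of left special words of length $m\geq m_1$ is
non-decreasing and bounded, and the same holds on the right. Enlarge $m_1$ so
that both numbers are constant. The left special words of length at least
$m_1$ are then prefixes of finitely many infinite words. A bispecial word $W$
of such a length has distinguished letters $a_0,a_0'$ such that $aWa'$ occurs
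in $\sC$ exactly when $aW$ and $Wa'$ occur, and $a=a_0$ or $a'=a_0'$.

A \emph{jump} of $\sC$ is a word $U=aWa'$ which does not occur in $\sC$,
although $aW$ and $Wa'$ do. We call $W$ its \emph{centre}. It is bispecial.
For $|W|\geq m_1$, take $x,y\in\sC$ meeting along $W$ and spelling $aWa_0'$
and $a_0Wa'$. Put $\xi_t(U)=\ini\Xi_t(x,y)$. Since $\Xi_\eta\geq0$ on $\sC$,
all these twists have the same sign, namely that of $\eta(t_\eta)$.

\begin{lemma}\label{cost}
Let $t<t_\eta$, and let $b$ be a closed word whose factors of length $m_1+1$
occur in $\sC$. Let $\omega\leq\infty$ be the least value of $\omega_t$ on
the centres of the jumps which are factors of $b$. Then
\[ v\big(\ell_t(b)-f(t)\nu(b)\big)\geq\omega . \]
This uses only Lemma \ref{constant} and the fact that extension graphs are
trees in lengths at least $m_1$. If $\omega<\infty$, equality holds and
\[ \ini\big(\ell_t(b)-f(t)\nu(b)\big)=\sum_Ub(U)\,\xi_t(U), \]
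where $U$ runs over the jumps whose centre has $\omega_t=\omega$.
\end{lemma}

\begin{proof}
Let $\tilde b\in\sM(\sC)$ agree with $b$ on the words of length $m_1+1$, and
put $h=b-\tilde b$. The quantity to be computed is
$\langle\psi_t,h\rangle$. Let $\mathcal W$ be the set of centres of the jumps
in $b$.

First, $h(aVa')=0$ whenever $V$ has no factor in $\mathcal W$. This follows
by induction on $|V|$. Both $b$ and $\tilde b$ are supported on the edges of
the extension tree of $V$, and they have the same marginals $aV$ and $Va'$.

If $x$ and $y$ meet along $V$, the formal sum of the orbits of $[x,y]$ and
$[y,x]$, minus those of $x$ and $y$, is an integral measure. Call it a
\emph{square} with centre $V$. It vanishes on $aV'a'$ unless $V$ is a factor
of $V'$. On the words $aVa'$ it is an elementary $2\times2$ pattern of signs.
Its pairing with $\psi_t$ is $\Xi_t(x,y)$, which has valuation $\omega_t(V)$.

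Suppose an integral measure vanishes on the words of length $|V|+1$. Then the
matrix of its values on the words $aVa'$ has zero row and column sums, and so
is an integer combination of such patterns. Subtracting squares in order of
length, we write $\langle\psi_t,h\rangle$ as a convergent sum of twists. By
the preceding two paragraphs, we need only squares whose centres have a
factor in $\mathcal W$. This proves the inequality.

The only terms of valuation $\omega$ have centre $W\in\mathcal W$ with
$\omega_t(W)=\omega$. No proper factor of such a $W$ lies in $\mathcal W$, so
the earlier squares do not affect the words $aWa'$. For each jump $U$ with
centre $W$, subtract $b(U)$ times the square used to define $\xi_t(U)$. What
remains on the words $aWa'$ is supported on the extension tree and has zero
marginals, so it is zero. The leading terms have the same sign, and do not
cancel.
\end{proof}

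Let $\Lambda\subset\K$ be the additive group generated by the $\nu(e)$. Its
elements are represented by sequences of integers of size $O(T)$, so it
embeds in $k$. Applying Lemma \ref{cost} to one closed word, we see that
$c\leq f(t)\leq K$, and that $f(t)-f(t')\geq c(t-t')$ for $t'<t$. For
$n\in\Lambda$ put
\[ Y_n(t)=\ini\big(\exp(-nf(t))\big). \]

By Lemma \ref{cost}, the product of the $\mu_t(e)$ along a closed path $b$ of
$G_{m_1}(\sC)$ is $Y_{\nu(b)}(t)$. This graph is strongly connected. So for a
word $W$ of $\sC$ with $|W|\geq m_1$, the quotient of
$\prod_{e\text{ in }W}\mu_t(e)$ by $Y_{\nu(W)}(t)$ depends only on $t$ and on
the first and last $m_1$ letters of $W$. By Lemma \ref{initial}, there is
therefore a \emph{finite} set $\sS$ of $\F$-valued functions of $t$ such that
\begin{equation}\label{finiteset}
\xi(U)\in\sS\cdot Y_{\nu(W)}\qquad
\text{for every jump $U$ with centre $W$, $|W|\geq m_1$.}
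\end{equation}

\subsection{A finiteness lemma}

\begin{lemma}\label{ratios}
For every $P$ there is a number $Q$, depending only on $P$ and $|\sS|$, with
the following property. Let $S$ be any infinite set of parameters
$t<t_\eta$. Then at most $Q$ constants $\varrho\in k^*$ satisfy an identity
$F_1=\varrho F_2$ on $S$ in which $F_1$ and $F_2$ vanish nowhere on $S$, and
each is a sum of at most $P$ functions from $\sS\cdot\{Y_n:n\in\Lambda\}$.
\end{lemma}

\begin{proof}
The $Y_n$ are linearly independent over $k$ on every infinite set of
parameters. Indeed, in a relation, the terms with a given value of
$\lim n/T$ form a relation by themselves. After dividing by one of them, we
may assume that $0=n_1<\dots<n_r=o(T)$. Take $r$ distinct parameters $t_j$,
and put $x_j=\exp(-f(t_j))$. The determinant $\det(x_j^{n_i})$ is a
Vandermonde determinant times a Schur polynomial in the $x_j$. The Schur
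polynomial has non-negative integer coefficients, so the determinant has
absolute value $e^{o(T)}$. It is thus non-zero in $k$.

Let $\F'$ be the ultrapower of $\F$ by a non-principal ultrafilter on $S$. By
the above it contains the group algebra $k[\Lambda]$. Hence it has a
valuation $v'$ which is trivial on $k$ and has $v'(Y_n)=n$.

Put $\sS_1=\sS$. Obtain $\sS_{i+1}$ from $\sS_i$ by adjoining the non-zero
sums $g+g'Y_n$ with $g,g'\in\sS_i$ and $v'(g)=v'(g'Y_n)$. Each pair $g,g'$
allows at most one $n$, so $|\sS_P|$ is bounded in terms of $P$ and $|\sS|$.
By repeatedly combining terms of equal valuation, we can write
$F_j=g_jY_{n_j}(1+y_j)$ with $g_j\in\sS_P$ and $v'(y_j)>0$. If
$F_1/F_2=\varrho$, then the pair $(g_1,g_2)$ determines $n_1-n_2$. It then
determines $\varrho$, as the residue class of $g_1Y_{n_1-n_2}/g_2$.
\end{proof}

\subsection{Proof of Proposition \ref{dense}(2)}
Let $\Lambda_0\subset\Lambda$ be generated by the lengths $\nu(b)$ of the
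closed paths in $G_{m_1}(\sC)$. Fix $t'<t_\eta$ in $I$. For large $m$, apply
Lemma \ref{perturb} at $t'$, with the sign \emph{opposite} to that of
$\eta(t_\eta)$. We get a minimal weight $\eta'$ and a component $\sC'$. Lemma
\ref{constant} gives a function $f'(t)$ for $\sC'$, defined for $t<t'$.

Pairs meeting along long words have opposite signs $\ve$ in $\sC$ and in
$\sC'$. Since $\sC$ has arbitrarily long bispecial words, $\sC'\neq\sC$. By
(\ref{count}) the two sets have the same number of words of each length. So
some jump of $\sC$ occurs in $\sC'$. The centre of any such jump has length
at least $m$.

Fix $t<t'$. Let $\omega$ be the least value of $\omega_t$ on these centres,
and let $\sU$ be the set of the jumps occurring in $\sC'$ which attain it.
The centres are prefixes of finitely many fixed infinite words, and
$\omega_t$ increases strictly along each. So $|\sU|\leq P$, where $P$ depends
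only on $\sC$.

Call a closed word \emph{good} if all its factors $aVa'$ with
$\omega_t(V)\leq\omega$ occur in $\sC'$. As $m$ is large, good words are
closed paths in $G_{m_1}(\sC)$. The cycles of $G_{m'}(\sC')$ are good for
large $m'$. They generate the circulations on that graph, and these map onto
the circulations on $G_{m_1}(\sC)$. So the lengths of good words generate
$\Lambda_0$.

For a good word $b$, the inequality of Lemma \ref{cost}, applied to $\sC'$,
gives $v(\ell_t(b)-f'(t)\nu(b))>\omega$. Now apply the lemma to $\sC$. If $b$
has no factor in $\sU$, we get $v(f'(t)-f(t))>\omega$. If it has one, this
valuation equals $\omega$, and
\begin{equation}\label{balance}
\nu(b)\,\ini\big(f'(t)-f(t)\big)=\sum_{U\in\sU}b(U)\,\xi_t(U).
\end{equation}
Some cycle of $G_{m'}(\sC')$ has a factor in $\sU$. Hence every good word has
one, and satisfies (\ref{balance}).

Suppose $b$ is good and $b(U)\geq2$ for some $U\in\sU$. Cut $b$ at the
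beginnings of two occurrences of $U$, to get two shorter closed words. A
factor $aVa'$ of either is a factor of $b$, or else has $U$ as a factor of
$V$. In the second case $\omega_t(V)>\omega$. So both words are good.

It follows that $\Lambda_0$ is generated by the lengths of a finite set $\sG$
of good words with $b(U)\leq1$ for all $U\in\sU$. Each $b\in\sG$ contains a
jump of length greater than $m$, and a given closed word contains only
finitely many jumps. So the least number of letters of a word in $\sG$ tends
to infinity with $m$, uniformly in $t$.

The pair $(\sU,\sG)$ depends on $t$, but it has only countably many possible
values. So any uncountable set of parameters has an uncountable subset on
which it is constant.

Let $Q$ be given by Lemma \ref{ratios}. Carry out the construction for
$2^Q+1$ rapidly increasing values of $m$, shrinking the set of parameters
each time. We obtain sets $\sG_j$, all valid on one infinite set $S$ of
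parameters. Their least lengths $\nu_j=\min\nu(\sG_j)$ are strictly
increasing.

By (\ref{finiteset}), (\ref{balance}) and Lemma \ref{ratios}, all the ratios
$\nu(b)/\nu_j$, for $b\in\sG_j$, lie in one subset of $k$ with at most $Q$
elements. Hence there are $i<j$ with
\[ \nu(\sG_i)/\nu_i=\nu(\sG_j)/\nu_j . \]
These are ratios of integers of size $O(T)$, so the equality holds exactly
for almost all $T$. But $\nu(\sG_i)$ and $\nu(\sG_j)$ both generate
$\Lambda_0$. For almost all $T$ they are therefore sets of positive integers
with the same greatest common divisor. This forces $\nu_i=\nu_j$, a
contradiction.

So minimal weights have $s(\eta)=0$. This proves Proposition \ref{dense}(2),
and with it Theorems \ref{ground} and \ref{main}.
\qed

\begin{remark}
The transcendental trace supplies the continuum of length functions used in
the descent, and also the pole which makes the lengths $\nu$ integers. The
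bound $N$ keeps the defect of the matching elements bounded in the proof of
(\ref{claim}). The argument does not remove either hypothesis.
\end{remark}

\end{document}
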